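# Starshaped foliations of nonlocal minimal cones: the Hardt–Simon theorem for the fractional perimeter

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal C\subset\mathbb R^N$ be a cone that minimizes the fractional perimeter of order $s\in(0,1)$. We prove that each side of $\partial\mathcal C$ is foliated by the dilations of one smooth, starshaped, minimizing hypersurface. No assumption is made on the symmetries or on the singular set of the cone. If $\partial\mathcal C$ is smooth away from the vertex, we also prove that the leaves and the cone are the only nontrivial minimizers lying on one side of it. Consequently, every one-sided perturbation of a minimizer removes the singularities whose blow-ups are cones of this kind.

## 1. Introduction

Fix $N\ge2$ and $s\in(0,1)$. This paper concerns the sets that minimize the fractional perimeter and lie on one side of a minimizing cone. For measurable sets $A,A',E\subset\mathbb R^N$ and a ball $B$, put

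$$L(A,A')=\int_A\int_{A'}\frac{dx\,dy}{|x-y|^{N+s}},\qquad P_s(E;B)=L(E\cap B,E^c)+L(E\setminus B,B\setminus E).$$

Following Caffarelli, Roquejoffre and Savin [CRS], we call $E$ a *minimizer in $B$* if $P_s(E;B)\le P_s(F;B)$ whenever $F\setminus B=E\setminus B$. We call $E$ *$s$-minimal* in an open set $\Omega$ if it is a minimizer in every ball with closure in $\Omega$, and an *entire minimizer* if this holds with $\Omega=\mathbb R^N$. At the points of $\Omega$ where $\partial E$ is smooth, such a set satisfies

$$H_E(x):=\lim_{\rho\downarrow0}\int_{|y-x|>\rho}\frac{1_{E^c}(y)-1_E(y)}{|y-x|^{N+s}}\,dy=0. \tag{1.1}$$

The singularities of $s$-minimal sets are modelled on minimizing cones. These cones are flat if $N=2$ [SV], and if $N\le7$ and $s$ is close to $1$ [CV]. Dávila, del Pino and Wei [DPW] constructed nonlocal Lawson cones solving (1.1), whose stability is studied further in [GQWZ]. Singular minimizing cones have been found only recently. They are the Simons cone (Novaga and Paolini [NP] for $s$ near $1$; see also del Pino and Wei [PW1, PW2], who construct entire minimal graphs) and a Lawson cone in $\mathbb R^7$ for small $s$ (Palatucci [Pal]). Dipierro, Fernández-Real and Valdinoci [DFV] proved that, in the first dimension where singularities occur, at most countably many members of a monotone family of minimizers are singular.

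Here we ask whether every minimizing cone can be desingularized by a foliation of smooth minimizers, and whether the foliation is unique. For the classical perimeter this is the subject of the Hardt–Simon theorem. Cabré [Cab] showed that a foliation by nonlocal minimal surfaces calibrates its leaves (see also [Pag]), so the first question asks for a converse to his result. To our knowledge both questions were open for general cones. The constructions quoted above concern particular rotationally symmetric cones, and for those cones parts of our statements may overlap with them.

The complement of a set $E$ is starshaped with respect to the origin exactly when

$$tE\subset E\quad\text{for every }t\ge1. \tag{1.2}$$

We call $E$ a *cone* if $tE=E$ for every $t>0$. Where $\partial E$ is smooth, $\nu$ denotes the unit normal pointing into $E$. We use the following conditions on a set $\mathcal C\subset\mathbb R^N$.

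- **(C0)** $\mathcal C$ is a cone and an entire minimizer, and $\partial\mathcal C\neq\emptyset$.
- **(C1)** $\partial\mathcal C\setminus\{0\}$ is a smooth hypersurface.

Both conditions pass to the complement, so it suffices to describe one side of the cone. The main result is the following.

**Theorem 1.1.** *Let $\mathcal C$ satisfy (C0).*

*(i) There is an entire minimizer $U$ with $\overline U\subset\mathcal C$ and $\operatorname{dist}(0,U)=1$, whose boundary is of class $C^\infty$ and is met exactly once by each ray of $\mathcal C$ issuing from the origin. The hypersurfaces $\ell\,\partial U$, $\ell>0$, foliate $\mathcal C$, and $\ell U\to\mathcal C$ as $\ell\to0$.*

*(ii) There is $c>0$, depending only on $N$ and $s$, such that $\langle x,\nu(x)\rangle\ge c|x|^{1-N}$ for all $x\in\partial U$.*

*(iii) Assume also (C1). Then every entire minimizer contained in $\mathcal C$ is $\emptyset$, $\mathcal C$, or $\ell U$ for some $\ell>0$.*

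Part (iii) requires neither strict stability nor strict minimality. We do not know whether it holds without (C1).

Applying (i) on both sides gives the foliation that enters the calibration of [Cab].

**Corollary 1.2.** *Let $\mathcal C$ satisfy (C0). There is a continuous function $u:\mathbb R^N\to\mathbb R$, positively homogeneous of degree one, with $\{u>0\}=\mathcal C$ and $\{u=0\}=\partial\mathcal C$, all of whose superlevel sets are entire minimizers. Outside $\partial\mathcal C$ it is smooth, $\nabla u\ne0$, and*

$$\mathrm{p.v.}\int_{\mathbb R^N}\frac{\operatorname{sign}(u(x)-u(y))}{|x-y|^{N+s}}\,dy=0.$$

Let $N_s$ be the least dimension in which some cone satisfying (C0) is not a half-space.

**Corollary 1.3.** *For every $N\ge N_s$ there is an entire minimizer in $\mathbb R^N$ with smooth nonempty boundary which is not a half-space. In particular, by [Pal], such a set exists in $\mathbb R^7$ for all small $s$.*

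By contrast, for $s$ close to $1$ even stable $s$-minimal hypersurfaces of $\mathbb R^7$ are flat [DSTV].

Theorem 1.1 (iii) has the following local consequence.

**Theorem 1.4.** *Let $E$ be a minimizer in $B_1$ with $0\in\partial E$, and assume that every blow-up of $E$ at $0$ satisfies (C1). Then there is $r>0$ such that $\partial F\cap B_r$ is smooth for every minimizer $F\ne E$ in $B_1$ with $F\subset E$ or $F\supset E$.*

In the critical dimension this improves the countability statement of [DFV] to local finiteness.

**Corollary 1.5.** *Let $N=N_s$ and $r<1$. In a family of distinct minimizers in $B_1$ that is totally ordered by inclusion, only finitely many members have a singular point in $B_r$.*

The smoothness in Theorem 1.1 is a case of a more general fact, valid in every dimension.

**Theorem 1.6.** *Let $E$ be $s$-minimal in an open set $\Omega$. Assume that $E$ satisfies (1.2) and is not a cone. Then $\partial E\cap\Omega$ is of class $C^\infty$, and $\langle x,\nu(x)\rangle>0$ on it.*

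In the limit case of the classical perimeter, foliations appear in [BDG] for the Simons cone. Hardt and Simon [HS] proved existence, uniqueness and the perturbation theorem for cones with an isolated singularity. Wang [W] proved existence for all minimizing cones, also by means of starshaped data and dilations. Edelen and Székelyhidi [ES] proved uniqueness for certain cylindrical cones. The uniqueness proof in [HS] rests on asymptotic expansions of Jacobi fields, which we do not use.

Our starting point is the method by which Jarohs, Kulczycki and Salani [JKS] prove starshapedness for the fractional Laplacian. They compare a solution with its own dilation by a nonlocal maximum principle, and run a continuity argument in the dilation parameter. We apply the comparison to minimizers whose exterior datum is an inner parallel set of $\mathcal C$. A linear lower bound for the distance between $\partial E$ and $t\,\partial E$ then turns starshapedness into regularity. For uniqueness we dilate a leaf as far as a given minimizer allows, and show that it could be dilated further unless the two coincide. This last step is modelled on boundary Harnack arguments [DS, DJS].

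Section 2 fixes notation and contains the maximum principles. In Section 3 we prove Theorem 1.6, parts (i) and (ii) of Theorem 1.1, and Corollaries 1.2 and 1.3. Section 4 is devoted to uniqueness and its consequences.

## 2. Preliminaries

We write $B_r(x)$ for open balls, $B_r=B_r(0)$, and $\delta_E(x)=\operatorname{dist}(x,E^c)$. The letters $c,C$ denote positive constants depending only on $N$ and $s$. Inclusions, equalities and convergence of sets are understood up to null sets and in $L^1_{loc}$. We choose representatives so that $\partial E$ consists of the points all of whose neighbourhoods meet both $E$ and $E^c$ in positive measure. If $E$ is a minimizer in $B$, then $|\partial E\cap B|=0$ by (P2) below, and we take $E\cap B$ open. Inclusions between minimizers in $B$ then hold pointwise in $B$.

We shall use the finite measure

$$\mu(S)=\int_S\frac{dy}{(1+|y|)^{N+s}}.$$

A change of variables gives

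$$\lambda^{-s}\mu(S)\le\mu(\lambda S)\le\lambda^N\mu(S)\qquad(\lambda\ge1). \tag{2.1}$$

A fixed rigid motion also changes $\mu$ by at most a bounded factor.

Minimality is preserved by rigid motions, dilations, complementation and passage to smaller balls. We need the following known results. Those without another reference are in [CRS].

- **(P1)** Every exterior datum admits a minimizer in a ball $B$. Minimizers satisfy $P_s(E;B)\le L(B,B^c)<\infty$, so they are precompact in $L^1(B)$.
- **(P2)** If $E$ is a minimizer in $B_r(x)$ and $x\in\partial E$, then both $E$ and $E^c$ have measure at least $cr^N$ in $B_r(x)$.
- **(P3)** If $E_j$ are minimizers in $B$ and $E_j\to E$, then $E$ is a minimizer in $B$. The boundaries converge locally in $B$ in the Hausdorff sense, and on each compact subset of $B\setminus\partial E$ the sets $E_j$ and $E$ coincide for large $j$.
- **(P4)** Let $E$ be a minimizer in $B$ and $x\in\partial E\cap B$. Call $x$ *regular* if $\partial E$ is $C^\infty$ near $x$; then (1.1) holds. The point $x$ is regular if $\partial E$ has a tangent ball at $x$ on either side [CRS, BFV], or if $E$ is a Lipschitz epigraph near $x$ [FV]. In the situation of (P3), near a regular point of $E$ the sets $\partial E_j$ are, for large $j$, smooth graphs converging in $C^2$ [CRS, BFV].
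- **(P5)** Blow-ups of a minimizer at interior points of its boundary satisfy (C0). A cone $\mathcal C\times\mathbb R$ is minimizing if and only if $\mathcal C$ is. If $N=N_s$, then (C0) implies (C1), by dimension reduction.
- **(P6)** (Strict maximum principle [DSV].) If $E\subset F$ are minimizers in $B$ and $\partial E\cap\partial F\cap B\neq\emptyset$, then $E=F$.

The first lemma is a standard cut-and-paste inequality.

**Lemma 2.1.** *Let $E,F$ be minimizers in a ball $B$. Let $S\subset(E\setminus F)\cap B$ be measurable and put $S'=(E\setminus F)\setminus S$. Then*

$$L(S,F\setminus E)\le L(S,S').$$

*Proof.* Comparing $E$ with $E\setminus S$ and $F$ with $F\cup S$, we obtain

$$L(S,E^c)\le L(S,E\setminus S),\qquad L(S,F)\le L(S,F^c\setminus S).$$

The left-hand sides are finite. Their sum is $2L(S,F\setminus E)+J$, where $J=L(S,E\cap F)+L(S,E^c\cap F^c)$. The sum of the right-hand sides is $2L(S,S')+J$. ∎

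**Corollary 2.2.** *Let $E,F$ be minimizers in $B$ with $E\setminus B\subset F$ and $|F\setminus E|>0$. Then $E\subset F$.*

*Proof.* Take $S=E\setminus F$. Then $L(S,F\setminus E)=0$, so $|S|=0$. ∎

The next lemma quantifies (P6). It is a nonlinear form of the weak Harnack inequalities in [CC, DSV]. The proof adapts Caffarelli's device of enlarging a set by balls of variable radius [Caf], and needs no information on the singular sets.

**Lemma 2.3.** *Let $E\subset F$ be minimizers in $B_4$. Then*

$$\delta_F(x)\ge c\,\mu(F\setminus E)\qquad\text{for all }x\in\overline E\cap B_1.$$

*Proof.* We may assume that $E\ne F$, $\overline E\cap B_1\ne\emptyset$ and $F^c\neq\emptyset$. By (P6), $\delta_F>0$ on the compact set $\overline E\cap\overline B_2$. Fix $\eta\in C_c^\infty(B_2)$ with $0\le\eta\le1$ and $\eta=1$ in $B_1$, and put $\zeta=\eta^2$. The minimum

$$\varepsilon=\min\{\delta_F(x)/\zeta(x):\ x\in\overline E,\ \zeta(x)>0\}$$

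is positive and is attained at some point $\bar x$. It suffices to prove $\mu(F\setminus E)\le C\varepsilon$. Since $\mu$ is finite, we may assume that $\varepsilon$ is smaller than a constant depending on $N$ and $s$.

Put $r=\eta(\bar x)\in(0,1]$. Choose $\bar y\in\partial F$ nearest to $\bar x$, and write $\bar y=\bar x+\varepsilon r^2e$ with $|e|=1$. The ball $B_{\varepsilon r^2}(\bar x)\subset F$ touches $\partial F$ at $\bar y$. The function $|x-\bar y|-\varepsilon\zeta(x)$ is nonnegative on $\overline E$ and vanishes at $\bar x$, where it is smooth and has nonzero gradient. Hence $\bar x\in\partial E$, and $E$ has an exterior tangent ball there. By (P4), both points are regular and

$$H_E(\bar x)=H_F(\bar y)=0. \tag{2.2}$$

We now construct a diffeomorphism that maps $E$ into $F$, sends $\bar x$ to $\bar y$, and is conformal at $\bar x$. In $B_r(\bar x)$ we have $\eta\le Cr$, and therefore

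$$\zeta\le Cr^2,\qquad|\nabla\zeta|\le Cr,\qquad|D^2\zeta|\le C.$$

Choose $T=\lambda O$, with $\lambda>0$ and $O$ a rotation, such that

$$T^{\top}e=e+\varepsilon\nabla\zeta(\bar x),\qquad|T-I|\le C\varepsilon r.$$

Define the matrix

$$M=\frac{T-I-\varepsilon\,e\,\nabla\zeta(\bar x)^{\top}}{\varepsilon r^2}.$$

Then $M^{\top}e=0$ and $|M|\le C/r$. In particular $|e+Mz|^2=1+|Mz|^2$. Fix $\chi\in C_c^\infty(B_1)$ with $0\le\chi\le1$ and $\chi=1$ near $0$, and set

$$\Phi(x)=x+\varepsilon\,\zeta(x)\,\chi\Big(\frac{x-\bar x}{r}\Big)\frac{e+M(x-\bar x)}{|e+M(x-\bar x)|}.$$

For $k\le2$, the $k$-th derivatives of the last two factors are bounded by $Cr^{-k}$. Thus

$$\|\Phi-\mathrm{id}\|_{C^2(\mathbb R^N)}\le C\varepsilon,\qquad\Phi(\bar x)=\bar y,\qquad D\Phi(\bar x)=T.$$

So $\Phi$ is a diffeomorphism, equal to the identity outside $B_r(\bar x)$. For $x\in E$ we have $|\Phi(x)-x|\le\varepsilon\zeta(x)\le\delta_F(x)$. Hence $\Phi(E)\subset F$ up to a null set.

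Taylor's formula gives, for all $z\ne0$,

$$\frac{\det D\Phi(\bar x+z)}{|\Phi(\bar x+z)-\bar y|^{N+s}}=\frac{\lambda^{-s}+O(\varepsilon\min\{|z|,1\})}{|z|^{N+s}}.$$

The error term is integrable because $0<s<1$. Moreover, $\Phi^{-1}(B_\rho(\bar y))$ differs from $B_{\rho/\lambda}(\bar x)$ within a shell of width $O(\rho^2)$, which contributes $O(\rho^{1-s})$ to the integral in (1.1). Changing variables and using (2.2), we obtain

$$|H_{\Phi(E)}(\bar y)|=|H_{\Phi(E)}(\bar y)-\lambda^{-s}H_E(\bar x)|\le C\varepsilon.$$

Using (2.2) again,

$$c\,\mu(F\setminus\Phi(E))\le2\int_{F\setminus\Phi(E)}\frac{dy}{|y-\bar y|^{N+s}}=H_{\Phi(E)}(\bar y)-H_F(\bar y)\le C\varepsilon.$$

Finally, the density of $\mu$ is Lipschitz, so a change of variables gives $|\mu(\Phi(E))-\mu(E)|\le C\varepsilon$. Therefore

$$\mu(F\setminus E)=\mu(F\setminus\Phi(E))+\mu(\Phi(E))-\mu(E)\le C\varepsilon.\qquad∎$$

## 3. Starshapedness

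We begin with an elementary observation.

**Lemma 3.1.** *If $E$ satisfies (1.2), then*

$$\mu(E\setminus tE)\ge2^{-N-1}(t-1)\,\mu(E\setminus2E)\qquad\text{for }1<t\le2.$$

*If $E$ is not a cone, then $\mu(E\setminus2E)>0$.*

*Proof.* Let $k$ be the least integer with $t^k\ge2$. Since $\log t\ge(t-1)\log2$, we have $k\le2/(t-1)$. The sets $t^j(E\setminus tE)$, $0\le j<k$, cover $E\setminus2E$. By (2.1), each has measure at most $2^N\mu(E\setminus tE)$. This proves the inequality. If $E=2E$, then (1.2) gives $tE=E$ for $1\le t\le2$, and hence for all $t>0$. ∎

**Proof of Theorem 1.6.** Fix $x_0\in\partial E\cap\Omega$ and $R>0$ with $\overline{B_{5R}(x_0)}\subset\Omega$. For $t>1$ close to $1$, the sets $tE\subset E$ are both minimizers in $B_{4R}(x_0)$. Apply Lemma 2.3, after a translation and a dilation, together with Lemma 3.1. We obtain $\kappa,\tau>0$ such that

$$\delta_E(tx)\ge\kappa(t-1)\qquad\text{for }x\in\overline E\cap B_{R/2}(x_0),\quad1<t<1+\tau. \tag{3.1}$$

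Taking $x=x_0$ shows that $x_0\ne0$.

Let $x\in\overline E$ with $|x-x_0|<\min\{R,\kappa\}/2$, and let $0<\sigma<\tau$ and $|z|<\kappa/2$. The point $x+\sigma(x_0+z)$ is at distance less than $\kappa\sigma$ from $(1+\sigma)x$. By (3.1), it belongs to $E$. Thus one fixed truncated open cone with axis $x_0$, translated to any point of $\overline E$ near $x_0$, is contained in $E$. It follows that $E$ is a Lipschitz epigraph near $x_0$, and $x_0$ is regular by (P4).

Dividing (3.1) at $x=x_0$ by $t-1$ and letting $t\downarrow1$, we get $\langle x_0,\nu(x_0)\rangle\ge\kappa$. ∎

**Lemma 3.2.** *Let $\mathcal C$ satisfy (C0), and let $G\subset\mathcal C$ be a nonempty entire minimizer. Then $R^{-1}G\to\mathcal C$ as $R\to\infty$.*

*Proof.* We have $\partial G\ne\emptyset$. By (P1) and (P3), every sequence $R_j\to\infty$ has a subsequence along which $R_j^{-1}G$ converges to an entire minimizer contained in $\mathcal C$, with $0$ on its boundary. Since $0\in\partial\mathcal C$, the limit is $\mathcal C$ by (P6). ∎

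**Proof of Theorem 1.1 (i).** Write $\delta=\delta_{\mathcal C}$, a function homogeneous of degree one. On the sphere $\partial B_\rho$, which is connected, it takes all values between $0$ and a fixed positive multiple of $\rho$. Hence

$$\{a<\delta<b\}\ \text{ is open and unbounded whenever }0\le a<b. \tag{3.2}$$

Put $D=\{\delta\ge1\}$, so that $tD=\{\delta\ge t\}\subset D$ for $t\ge1$. For $R>1$, let $E_R$ be a minimizer in $B_R$ that equals $D$ outside $B_R$.

*Step 1: $E_R\subset D$.* Let $|z|<1$. The set $\mathcal C+z$ is an entire minimizer containing $D$. If $0<\delta(x)<1-|z|$, then $x+z\in(\mathcal C+z)\setminus D$. By (3.2), $(\mathcal C+z)\setminus E_R$ has positive measure. Corollary 2.2 gives $E_R\subset\mathcal C+z$.

Let $z$ run through a countable dense subset of $B_1$. If $\delta(x)<1$, then $B_1(x)$ contains an open subset of $\mathcal C^c$, so $x\notin\mathcal C+z$ for one of these $z$. This proves the step.

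*Step 2: $E_R$ satisfies (1.2).* Let $t>1$. The set $tE_R$ is a minimizer in $B_{tR}$, and hence in $B_R$. By Step 1,

$$tE_R\subset tD\subset D.$$

Thus $tE_R\subset E_R$ outside $B_R$. Moreover, $E_R\setminus tE_R$ contains $\{1<\delta<t\}\setminus B_R$, which has positive measure by (3.2). Corollary 2.2 gives $tE_R\subset E_R$.

*Step 3: $R^{-1}E_R\to\mathcal C$ as $R\to\infty$.* These sets are minimizers in $B_1$, and their exterior data $\{\delta\ge1/R\}$ converge to $\mathcal C$. By (P1) and (P3), they subconverge to a minimizer $E_\infty\subset\mathcal C$ in $B_1$ that equals $\mathcal C$ outside $B_1$. Then $P_s(E_\infty;B_1)=P_s(\mathcal C;B_1)$, and the same equality holds in every larger ball. So $E_\infty$ is an entire minimizer. It shares boundary points with $\mathcal C$ outside $\overline B_1$, and (P6) gives $E_\infty=\mathcal C$.

*Step 4: the leaf.* Put $d_R=\operatorname{dist}(0,E_R)$. Step 1 gives $d_R\ge1$, and Step 3 gives $d_R/R\to0$. The sets $d_R^{-1}E_R$ are minimizers in balls whose radii tend to infinity. They avoid $B_1$ and have a boundary point on $\partial B_1$. A subsequence therefore converges to an entire minimizer $U\subset\mathcal C$ that satisfies (1.2) and $\operatorname{dist}(0,U)=1$.

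In particular, $U$ is not a cone. By Theorem 1.6, $\partial U$ is smooth and $\langle x,\nu\rangle>0$ on it. By (P6), $\overline U\subset\mathcal C$. By Lemma 3.2, $\ell U\to\mathcal C$ as $\ell\to0$.

If $x\in\mathcal C$, then (P3) gives $x\in\ell U$ for small $\ell$. Thus the ray through $x$ starts outside $\overline U$ and eventually enters $U$. At each intersection with $\partial U$ it crosses transversally into $U$, so there is exactly one intersection. By the implicit function theorem, the relation

$$u(x)=\ell\iff x\in\ell\,\partial U \tag{3.3}$$

defines a smooth positive function on $\mathcal C$, homogeneous of degree one. Since $\langle x,\nabla u\rangle=u>0$, its level sets foliate $\mathcal C$.

**Proof of (ii).** We have $U\cap B_2\subset U\setminus2U$. Applying (P2) at a point of $\partial U\cap\partial B_1$ gives $\mu(U\setminus2U)\ge c$.

Let $x\in\partial U$, $R=2|x|$ and $1<t<2$. Lemma 2.3 at scale $R$, followed by (2.1) and Lemma 3.1, yields

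$$\delta_U(tx)\ge cR\,\mu\big(R^{-1}(U\setminus tU)\big)\ge cR^{1-N}\mu(U\setminus tU)\ge cR^{1-N}(t-1).$$

Divide by $t-1$ and let $t\downarrow1$. ∎

**Proof of Corollary 1.2.** Define $u$ by (3.3) in $\mathcal C$, and put $u=0$ on $\partial\mathcal C$. On the other side of the cone, let $-u$ be the function given by the same construction.

For $\ell>0$, the closed set $\{u\ge\ell\}=\ell\overline U$ does not meet $\partial\mathcal C$, and the same holds for $\{u\le-\ell\}$. Hence $u$ is continuous. Each superlevel set is $\mathcal C$, a dilation of $U$, or the complement of a dilation of the corresponding set on the other side. The integral in the statement is $H_{\{u>u(x)\}}(x)$, which vanishes by (1.1). ∎

**Proof of Corollary 1.3.** By (P5), $\mathbb R^N$ contains a cone $\mathcal C$ satisfying (C0) that is not a half-space. The associated set $U$ is smooth. It is not a half-space, because $\ell U\to\mathcal C$. ∎

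## 4. Uniqueness

We first show that two minimizers which are nearly ordered in measure are ordered on their smooth parts. Write $x=(x',x_N)$, denote balls of $\mathbb R^{N-1}$ by $B'_r$, and put $Q_r=B_r'\times(-r,r)$.

**Lemma 4.1.** *Let $E,F$ be entire minimizers that coincide in $Q_4$ with $\{x_N<a(x')\}$ and $\{x_N<b(x')\}$ respectively. Assume that $a$ and $b$ are smooth, and that they and their first and second derivatives are bounded in norm by $1/2$. If $a\ge b$ at some point of $B_1'$, then*

$$\mu(F\setminus E)\le C\mu(E\setminus F).$$

*Proof.* Put $v=a-b$. After a horizontal translation, we may assume that $v(0)\ge0$ and that the graph description holds over $B_3'$. Let $m=\mu(E\setminus F)$, so that

$$\int_{B_3'}v^+\le Cm. \tag{4.1}$$

*Step 1: an inequality for $v$.* Fix $x'\in B_1'$, and let $p=(x',a(x'))$ and $q=(x',b(x'))$. Put

$$\Psi(t)=\int_0^t(1+\sigma^2)^{-(N+s)/2}d\sigma,\qquad k(y)=|y|^{-N-s}1_{Q_1^c}(y).$$

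Integrating vertically in $p+Q_1$, the equation $H_E(p)=0$ becomes

$$2\,\mathrm{p.v.}\int_{B_1'}\Psi\Big(\frac{a(x'+z)-a(x')}{|z|}\Big)\frac{dz}{|z|^{N-1+s}}=\int(1_{E^c}-1_E)(y)\,k(y-p)\,dy.$$

Subtract the corresponding identity for $F$ at $q$. Since $k\in BV(\mathbb R^N)$, we have $\|k(\cdot-p)-k(\cdot-q)\|_{L^1}\le C|v(x')|$. Also, $k(y-p)$ is comparable to $(1+|y|)^{-N-s}$ outside $p+Q_1$. Consequently

$$\begin{aligned}I(x')&:=\mathrm{p.v.}\int_{B_1'}\frac{v(x'+z)-v(x')}{|z|^{N+s}}\,w(z)\,dz\\&\ \ge c\,\mu\big((F\setminus E)\setminus(p+Q_1)\big)-Cm-C|v(x')|.\end{aligned} \tag{4.2}$$

Here $w(z)$ is the mean value of $\Psi'$ between the difference quotients of $a$ and $b$. Because $\Psi'$ is even and Lipschitz, the bounds on $a$ and $b$ give

$$c\le w\le1,\qquad|w(z)-w(-z)|\le C|z|.$$

Hence, for $r\le1$ and $\varphi\in C^2(B_r'(x'))$,

$$\Big|\,\mathrm{p.v.}\int_{B_r'}\frac{\varphi(x'+z)-\varphi(x')}{|z|^{N+s}}\,w(z)\,dz\Big|\le Cr^{1-s}\big(|\nabla\varphi(x')|+\sup|D^2\varphi|\big). \tag{4.3}$$

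*Step 2: $v\le C_1m$ in $\overline{B'_{1/2}}$, with $C_1=C_1(N,s)$.* Let $K$ be the maximum of $(1-|\cdot|^2)^{N-1}v$ on $\overline{B_1'}$. We may assume $K>0$. Let $x'$ be a maximum point, and put

$$d=1-|x'|^2,\qquad r=\theta d,\qquad0<\theta\le1/8.$$

The function $\varphi=K(1-|\cdot|^2)^{1-N}$ touches $v$ from above at $x'$. In $B_r'(x')$ its first and second derivatives are bounded by $Cv(x')d^{-2}$. Use (4.3) for $|z|<r$ and (4.1) for $r<|z|<1$. This gives

$$I(x')\le C\theta^2r^{-1-s}v(x')+Cr^{-N-s}m-c\,r^{-1-s}v(x').$$

On the other hand, (4.2) gives $I(x')\ge-Cm-C\theta^{1+s}r^{-1-s}v(x')$. Fixing $\theta$ small, depending on $N$ and $s$, we obtain $v(x')\le Cd^{1-N}m$. Thus $K\le Cm$, which proves the step.

*Step 3: conclusion.* Let $\omega$ be the maximum of $v-16C_1m|\cdot|^2$ on $\overline{B'_{1/2}}$. Since $v(0)\ge0$, we have $\omega\ge0$. By Step 2, the maximum is attained at a point with $|x'|\le1/4$, and there $0\le v(x')\le C_1m$.

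The function $\varphi=\omega+16C_1m|\cdot|^2$ satisfies $\varphi\ge v^+$ in $B'_{1/2}$ and $\varphi(x')=v(x')$. In particular, $v\le\varphi-v^-$ in $B'_{1/4}(x')$. Use (4.3) for $|z|<1/4$ and (4.1) for $1/4<|z|<1$. We get

$$I(x')\le Cm-c\int_{B_1'(x')}v^-\le Cm-c\,\mu\big((F\setminus E)\cap(p+Q_1)\big).$$

Together with (4.2), this gives $\mu(F\setminus E)\le Cm$. ∎

The ordering can now be carried across the vertex. Write $\mu_R(S)=\mu(R^{-1}S)$.

**Lemma 4.2.** *Let $\mathcal C$ satisfy (C0) and (C1). There is $\Lambda\ge1$, depending only on $\mathcal C$ and $s$, with the following property. If $E,F\subset\mathcal C$ are nonempty entire minimizers, then for all sufficiently large $R$,*

$$\mu_R(F\setminus E)>\Lambda\,\mu_R(E\setminus F)\quad\Longrightarrow\quad E\cap B_R\subset F.$$

*Proof.* Let $A=\{1\le|x|\le2\}$. By (C1), we can cover $\partial\mathcal C\cap A$ by finitely many sets $\Theta_i(Q_1)$. Here the $\Theta_i$ are similarities, and $\Theta_i^{-1}(\mathcal C)$ is in $Q_5$ the subgraph of a function of $C^2$ norm at most $1/4$.

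Put $E'=R^{-1}E$ and $F'=R^{-1}F$. By Lemma 3.2, (P3) and (P4), two facts hold for large $R$. First, $E'$ and $F'$ are graphs as in Lemma 4.1 in each of these charts. Second, they coincide with $\mathcal C$ on $A\setminus\bigcup_i\Theta_i(Q_1)$.

The finitely many $\Theta_i$ change $\mu$ by bounded factors. So if $\Lambda$ is large and $\mu(F'\setminus E')>\Lambda\mu(E'\setminus F')$, Lemma 4.1 gives $E'\cap A\subset F'$.

Let $S=(E'\setminus F')\cap B_1$. Then $S'=(E'\setminus F')\setminus S$ lies outside $B_2$. For $x\in B_1$ we have $|x-y|\le1+|y|$, and also $|x-y|\ge(1+|y|)/3$ if $|y|\ge2$. Lemma 2.1 therefore gives

$$|S|\,\mu(F'\setminus E')\le L(S,F'\setminus E')\le L(S,S')\le3^{N+s}|S|\,\mu(E'\setminus F').$$

If $\Lambda\ge3^{N+s}$, this forces $|S|=0$. ∎

**Proof of Theorem 1.1 (iii).** For $\ell\ge0$, put $U(\ell)=\{x\in\mathcal C:u(x)>\ell\}$, with $u$ as in (3.3). Thus $U(0)=\mathcal C$, and $U(\ell)=\ell U$ for $\ell>0$.

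Let $G\subset\mathcal C$ be a nonempty entire minimizer. The set of $\ell\ge0$ for which $G\subset U(\ell)$ is closed, because the level sets of $u$ are null. It is bounded, because $\operatorname{dist}(0,U(\ell))=\ell$. Let $\ell_0$ be its maximum and put $V=U(\ell_0)$. We must prove $G=V$. Suppose instead that $|V\setminus G|>0$.

*Step 1: a lower bound for $V\setminus G$ at all large scales.* Since $U(\ell)$ increases to $V$ as $\ell\downarrow\ell_0$, there is $\ell_1>\ell_0$ with $|U(\ell_1)\setminus G|>0$. For large $R$, the conclusion of Lemma 4.2 fails for $E=U(\ell_1)$ and $F=G$. Hence

$$\mu_R(G\setminus U(\ell_1))\le\Lambda\mu_R(U(\ell_1)\setminus G)\le\Lambda\mu_R(V\setminus G).$$

It follows that

$$\mu_R(V\setminus U(\ell_1))\le(1+\Lambda)\,\mu_R(V\setminus G)\qquad\text{for all large }R. \tag{4.4}$$

*Step 2: choice of a closer leaf.* Put $\gamma=(1+\Lambda)^{-2}$. We claim that there are $\ell_2\in(\ell_0,\ell_1)$ and a sequence $R_j\to\infty$ such that

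$$\mu_{R_j}(V\setminus U(\ell_2))<\gamma\,\mu_{R_j}(V\setminus U(\ell_1)). \tag{4.5}$$

Suppose first that $\ell_0>0$. For an integer $k\ge2$, let $t=(\ell_1/\ell_0)^{1/k}$. The sets $t^i(V\setminus tV)$, $0\le i<k$, partition $V\setminus U(\ell_1)$. By (2.1), for every $R$,

$$\mu_R(V\setminus U(\ell_1))\ge k\,(\ell_0/\ell_1)^s\,\mu_R(V\setminus tV).$$

So (4.5) holds with $\ell_2=t\ell_0$ once $k$ is large.

Suppose next that $\ell_0=0$. Put $g(\ell)=\mu(\mathcal C\setminus U(\ell))>0$, so that $\mu_R(V\setminus U(\ell))=g(\ell/R)$. The set $\overline{U(\ell)}$ contains a point $x$ with $|x|=\ell$, and $\delta_{\mathcal C}(x)\le\ell$ there. Lemma 2.3 gives

$$g(\ell)\le C\ell\qquad(0<\ell<1).$$

Let $\theta=\gamma/2$. If $g(\theta\ell)\ge\gamma g(\ell)$ held for all $\ell$ in some interval $(0,\bar\ell]$ with $\bar\ell<1$, we would have

$$\gamma^kg(\bar\ell)\le g(\theta^k\bar\ell)\le C\theta^k\qquad\text{for every }k,$$

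which is impossible. Hence $g(\theta\ell)<\gamma g(\ell)$ along a sequence $\ell\to0$. This is (4.5), with $\ell_2=\theta\ell_1$ and $R_j=\ell_1/\ell$.

*Step 3: contradiction.* By (4.4) and (4.5), for large $j$,

$$\mu_{R_j}(V\setminus G)>(1+\Lambda)\,\mu_{R_j}(V\setminus U(\ell_2)).$$

Consequently

$$\begin{aligned}\mu_{R_j}(U(\ell_2)\setminus G)&\ge\mu_{R_j}(V\setminus G)-\mu_{R_j}(V\setminus U(\ell_2))\\&>\Lambda\,\mu_{R_j}(V\setminus U(\ell_2))\ge\Lambda\,\mu_{R_j}(G\setminus U(\ell_2)).\end{aligned}$$

Lemma 4.2, applied with $E=G$ and $F=U(\ell_2)$, gives $G\cap B_{R_j}\subset U(\ell_2)$ for all large $j$. Thus $G\subset U(\ell_2)$, contrary to the maximality of $\ell_0$. ∎

**Proof of Theorem 1.4.** By complementation it suffices to treat $F\subset E$. If the statement fails, there are minimizers $F_j\subset E$ in $B_1$, with $F_j\ne E$, that have singular points $x_j\to0$. By (P6), $x_j\neq0$.

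Along a subsequence, $|x_j|^{-1}E$ converges to a cone $\mathcal C$ satisfying (C0) and (C1). We may also assume that $|x_j|^{-1}F_j$ converges to an entire minimizer $G\subset\mathcal C$, and that $x_j/|x_j|\to x\in\partial G$.

By Theorem 1.1 (iii), $G$ is $\mathcal C$ or a dilation of $U$. In both cases $x$ is a regular point of $G$, because $|x|=1$. By (P4), $x_j$ is a regular point of $F_j$ for large $j$, a contradiction. ∎

**Proof of Corollary 1.5.** Otherwise the family contains a strictly monotone sequence $F_j$ with singular points $x_j\to x\in\overline B_r$. Let $E$ be its union if it is increasing, and its intersection if it is decreasing.

By (P3), $E$ is a minimizer in $B_1$ and $x\in\partial E$. Each $F_j$ is different from $E$ and lies on one side of it. By (P5), all blow-ups of $E$ at $x$ satisfy (C1). Theorem 1.4, applied in a ball centred at $x$, shows that $x_j$ is regular for large $j$, a contradiction. ∎
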